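\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{ex}{Example}[section]
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\tr}{tr}
\def\F{\mathbb{F}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\Prob{\mathbb{P}}
\def\cD{\mathcal{D}}
\def\cL{\mathcal{L}}
\def\lam{\lambda}

\begin{document}
\setcounter{section}{-1}

\title[Linear graphs and representation varieties]{Linear graphs and random points of representation varieties of surface groups in a finite general linear group}
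\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An asymptotic formula is obtained for the mean number of homomorphisms from any finitely presented module over the group algebra of a surface group into a uniformly random representation of the group in $GL_n(\F_q)$. The surface is closed and hyperbolic, and need not be orientable. The formula is a sum over linear analogues of ribbon graphs, each weighted by $q^n$ raised to its Euler characteristic. It shows that, as $n\to\infty$, a random representation gives any fixed matrix over the group algebra its largest possible rank up to a bounded error. As applications, we prove that distinct primitive closed curves have independent Jordan forms in the limit, governed by the Cohen--Lenstra distribution, and that the corank of every nonzero element of the group algebra has a limit distribution.
\end{abstract}

\maketitle
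\tableofcontents

\section{Introduction}

This article describes a typical homomorphism from the fundamental group of a closed surface into the finite group $G=GL_n(\F_q)$, where $q$ is fixed and $n$ is large. We count the solutions of an arbitrary system of linear equations with coefficients in the group algebra of the surface. From this count we derive limit distributions for the action of closed curves and of their linear combinations.

Let $S$ be a closed connected surface with $\chi(S)=2-k<0$, and let $\pi=\pi_1(S)$. The size of the representation variety is classical:
\begin{equation}\label{eq:classical}
|\Hom(\pi,G)|=|G|^{k-1}\sum_{\lam\in\hat G}\iota(\lam)^k(\dim\lam)^{2-k}.
\end{equation}
Here $\iota(\lam)=1$ if $S$ is orientable \cite{Med}, and $\iota(\lam)$ is the Frobenius--Schur indicator otherwise \cite{FS}. Mulase and Yu \cite{MY} derived both cases from the expansion of a matrix integral in ribbon graphs and M\"obius graphs. Liebeck and Shalev \cite{LS} analyzed the sum for groups of Lie type. Formula (\ref{eq:classical}) counts the points of the variety, but it does not say how a given element of $\pi$ acts at a typical point. That is our subject.

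Choose $\phi\in\Hom(\pi,G)$ uniformly at random. It makes $\F_q^n$ into a right module $V_\phi$ over $A=\F_q[\pi]$. Every finitely presented $A$-module $Q$ has a finite free resolution, and hence an Euler characteristic $\chi(Q)$. For a finitely presented module $M$, put
\[
b(M)=\max\{\chi(M/M')\mid M'\subset M\text{ a finitely generated submodule}\},
\]
and let $c(M)$ be the number of submodules $M'$ at which the maximum is attained. We prove that both numbers are finite and that
\begin{equation}\label{eq:intromain}
\E\,|\Hom_A(M,V_\phi)|=c(M)\,q^{\,n\,b(M)}\big(1+O(q^{-n})\big).
\end{equation}
We also prove that $\dim\Hom_A(M,V)\ge b(M)\dim V$ for \emph{every} finite-dimensional module $V$. The space $\Hom_A(M,V)$ consists of the solutions in $V$ of the linear system that presents $M$. So a random representation gives the system the least possible number of independent solutions, up to an error that is bounded in probability.

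The constants can be computed for curves. Call an element of $\pi$ \emph{primitive} if it is nontrivial and not a proper power. If $\gamma$ is the $m$-th power of a primitive element, $m\ge1$, then
\begin{equation}\label{eq:introfix}
\E\,|\ker(\phi(\gamma)-1)|=\#\{\text{monic divisors of }t^m-1\text{ in }\F_q[t]\}+O(q^{-n}).
\end{equation}
More is true. Let $\gamma_1,\dots,\gamma_l$ be primitive elements, none conjugate to another or to the inverse of another. For a monic irreducible polynomial $p\ne t$, let $V_{i,p}$ be the $p$-primary component of $\F_q^n$, regarded as an $\F_q[t]$-module through $\phi(\gamma_i)$. For a finite set $I$ of pairs $(i,p)$ and finite $p$-primary modules $X_{i,p}$, we obtain
\begin{multline}\label{eq:introCL}
\lim_{n\to\infty}\Prob\big(V_{i,p}\cong X_{i,p}\text{ for all }(i,p)\in I\big)\\
=\prod_{(i,p)\in I}\frac{1}{|\Aut X_{i,p}|}\prod_{d\ge1}\big(1-q^{-d\deg p}\big).
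\end{multline}
Each factor is the Cohen--Lenstra distribution \cite{CL}, which is also the limit for a uniformly random invertible matrix \cite{Fulman}. Neither the topology of $S$ nor the intersections of the curves appear in the answer. Finally, for every nonzero $a\in A$, the dimension of $\ker\phi(a)$ converges in distribution, with no normalization.

Questions of this kind have been answered for two other families of target groups. Magee and Puder \cite{MP} determined the fixed point statistics of a random homomorphism from an orientable surface group into a symmetric group. Strong convergence was later proved in that model by Magee, Puder and van Handel \cite{MPvH}, and Cassidy \cite{Cassidy} gave another approach to the boundedness of the mean number of fixed points. Magee \cite{Magee} treated special unitary groups; see also Dahlqvist \cite{Dahlqvist}. For $GL_n(\F_q)$, the closest results concern \emph{free} groups, whose generators are independent random matrices. They are due to Eberhard and Jezernik \cite{EJ} and to Ernst-West, Puder and Seidel \cite{EPS}. The latter paper contains the free analogue of (\ref{eq:introfix}), and it rests on the freeness of one-sided ideals in a free group algebra. A closed surface group has neither independent generators nor this freeness. To our knowledge, even the boundedness of the left-hand side of (\ref{eq:introfix}) was not known for a general $\gamma$.

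Several ideas are borrowed. The use of modules comes from \cite{EPS}. The plan of filling in faces until a graph can be counted, and of truncating the character sum, comes from \cite{MP}. The cancellation of unmatched diagrams follows \cite{Magee,Cassidy}. In our setting vertices, edges and faces are vector spaces. They cannot be counted one at a time, so the combinatorial geometry of those papers is not available. We replace it by two inequalities between dimensions, one showing that the filling stops and one of Gauss--Bonnet type, and by a homological argument that computes $c(M)$.

The constants in our error terms depend on $q$, $S$ and $M$. We do not obtain a spectral gap for the action of $\pi$ on nonzero vectors, which would require uniformity in the length of $\gamma$. The other finite classical groups are not treated.

Section~\ref{sect:graph} introduces linear graphs and relates them to modules. In Section~\ref{sect:integral} we compute the mean number of copies of a linear graph in $V_\phi$. These means are summed in Section~\ref{sect:expansion} to give (\ref{eq:intromain}). The limit distributions are derived in Section~\ref{sect:limit}.

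\section{Linear graphs and modules over a surface group}
\label{sect:graph}

Write $\pi=\langle a_1,\dots,a_k\mid R\rangle$, where $k\ge3$ and $R=x_1\cdots x_{2k}$ is the word $[a_1,a_2]\cdots[a_{k-1},a_k]$ or $a_1^2\cdots a_k^2$. The symbols $a_i^{\pm1}$ are called \emph{letters}, and indices $s$ are taken modulo $2k$. The surface is a $2k$-gon with its sides glued, and it has a single vertex. We label each half-edge at the vertex by the letter that leaves along it. The \emph{corner} $s$ lies between the sides $x_s$ and $x_{s+1}$, so it is bounded by the half-edges $x_s^{-1}$ and $x_{s+1}$. A small circle around the vertex meets every half-edge and every corner once. We call this cycle the \emph{link}. Modules are right modules unless stated otherwise.

\begin{Def}
A \emph{linear graph} $\Gamma$ consists of a finite-dimensional $\F_q$-vector space $W$, a subspace $D_x\subset W$ for each letter $x$, and isomorphisms $D_x\to D_{x^{-1}}$, $w\mapsto wx$, those for $x$ and $x^{-1}$ being mutually inverse. An \emph{embedding} of $\Gamma$ in an $A$-module $V$ is an injective linear map $W\to V$ that commutes with these partial maps. The set of embeddings is $\Emb(\Gamma,V)$. We require every linear graph to have an embedding in some module.
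\end{Def}

We say that $wx_{s+1}\cdots x_{s+L}$ is \emph{defined} if the letters can be applied to $w$ one after another inside $\Gamma$. Let $U_s$ be the space of $w\in W$ for which $wx_{s+1}\cdots x_{s+2k}$ is defined. Such a path returns to $w$, because $\Gamma$ embeds in a module. Hence
\[
U_sx_{s+1}=U_{s+1},\qquad U_s\subset D_{x_s^{-1}}\cap D_{x_{s+1}}.
\]
The numbers of vertices, edges and faces are
\[
v(\Gamma)=\dim W,\qquad e(\Gamma)=\sum_{i=1}^k\dim D_{a_i},\qquad f(\Gamma)=\dim U_s.
\]
The Euler characteristic and the boundary length are
\[
\chi(\Gamma)=v-e+f,\qquad \partial(\Gamma)=\sum_{s}(\dim D_{x_s}-f)=2e-2kf\ge0 .
\]

\begin{Def}
An \emph{open $L$-path} is a vector $w\notin U_s$ such that $wx_{s+1}\cdots x_{s+L}$ is defined. A linear graph is \emph{$L$-closed} if it has no open $L$-path for any $s$. It is \emph{convex} if it is $2$-closed.
\end{Def}

An $L$-closed graph is also $(L+1)$-closed. Let $M_\Gamma$ be the module generated by $W$ with the relations given by the partial maps. Every embedding of $\Gamma$ factors through $M_\Gamma$, so $\Gamma$ embeds in $M_\Gamma$. A graph $\Gamma\subset M$ \emph{presents} $M$ if $M_\Gamma\to M$ is an isomorphism.

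If $\Gamma\subset V$ and $w\in W$, we can \emph{adjoin the edge} $(w,x)$ by adding $wx$ to $W$, $w$ to $D_x$, and $wx$ to $D_{x^{-1}}$. A graph that presents $V$ still does so afterwards. Every finitely presented module is presented by a linear graph: start from the span of the generators, and adjoin edges along all the words that occur in the relations. To \emph{fill} an open path means to adjoin, in order, the missing edges of the closed path $wx_{s+1}\cdots x_{s+2k}$.

\begin{lem}\label{lem:potential}
There is an integer-valued function $\Psi\ge5\chi$ on linear graphs that strictly decreases whenever an open $L$-path with $L\ge2$ is filled. Such a filling increases $\partial$ by at most $2(k-L)$.
\end{lem}

\begin{proof}
Let $I$ run over the $2k$ arcs of the link that consist of four consecutive half-edges, and put
\[
\Theta=4\sum_x\dim D_x-\sum_I\dim\Big(\sum_{x\in I}D_x\Big),\qquad \Psi=\Theta-6kf+5\chi .
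\]
Two adjacent spaces $D_x$ both contain the space $U_s$ of the corner between them. Therefore $\dim\sum_{x\in I}D_x\le\sum_{x\in I}\dim D_x-3f$. Summing over $I$ gives $\Theta\ge6kf$, so $\Psi\ge5\chi$.

Suppose that the filling adjoins $m\le2k-L$ edges that were not present. Say $\beta$ of them end at a vector already in the current space $W$, while each of the others creates a new vector. Let $f$ increase by $\delta\ge1$. Then $\chi$ changes by $\delta-\beta$, and $\partial$ changes by $2m-2k\delta\le2(k-L)$.

Each adjoined edge enlarges two of the spaces $D_x$, first at its source and then at its target. Each enlargement raises $\Theta$ by at most $4$. In two cases we can say more.
\begin{itemize}
\item If the target is a new vector, all four arcs through its half-edge gain a dimension, and $\Theta$ does not change.
\item Suppose that the source was created by the preceding edge. So far only the space of the arriving half-edge contains vectors outside the previous $W$. The departing half-edge is adjacent to the arriving one, so some arc contains the former and not the latter. This arc gains a dimension, and $\Theta$ rises by at most $3$.
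\end{itemize}
The path ends at $w$, so every edge that creates a vector is followed by another edge, which cannot be present already. Thus the second case occurs exactly $m-\beta$ times, and $\Theta$ rises by at most $3(m-\beta)+4\beta+4\beta$. The change in $\Psi$ is at most
\[
3m+5\beta-6k\delta+5(\delta-\beta)\le3(2k-2)-(6k-5)=-1 .\qedhere
\]
\end{proof}

The next lemma is a linear form of Dehn's argument. For related uses of hyperbolic geometry in group algebras, see \cite{AD}.

\begin{lem}\label{lem:resolution}
If $\Gamma$ is $(k+1)$-closed, then there is an exact sequence
\[
0\longrightarrow A^{f(\Gamma)}\longrightarrow A^{e(\Gamma)}\longrightarrow A^{v(\Gamma)}\longrightarrow M_\Gamma\longrightarrow0 .
\]
\end{lem}

\begin{proof}
The universal cover $\tilde S$ has vertex set $\pi$, with an edge joining $g'$ and $g=xg'$ for each letter $x$. The vertices $g_s$ of a face satisfy $g_s=x_{s+1}g_{s+1}$. We attach subspaces of $M=M_\Gamma$ to the cells: $Wg$ to the vertex $g$, $D_xg$ to the edge above, and $U_sg_s$ to the face. Consider the cellular chains with coefficients in $M$ whose coefficient on each cell lies in the attached subspace. They form a complex $C$ of free $A$-modules of ranks $v,e,f$, and $H_0(C)=M$ by the definition of $M_\Gamma$. Since $C$ is a subcomplex of $C_*(\tilde S;M)$ and $\tilde S$ is a plane, $H_2(C)=0$.

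A $1$-cycle of $C$ is the boundary of a finite $2$-chain $\xi$ with coefficients in $M$. Let $\mathcal F$ be the set of faces on which the coefficient of $\xi$ is not in the attached subspace. We show that $\mathcal F$ is empty.

The faces of $\tilde S$ are the chambers of the Coxeter group generated by the reflections in the sides of a regular hyperbolic $2k$-gon with angles $\pi/k$. If $\mathcal F$ is not empty, take a chamber in $\mathcal F$ of maximal length. Its descent set generates a finite group \cite[Section~4.7]{Davis}, so it consists of at most two sides, and these are adjacent. The other sides lead to longer chambers. Hence the chosen face has $2k-2$ consecutive sides across which the neighbor is not in $\mathcal F$. On each of these sides, both the coefficient of $\partial\xi$ and that of the neighbor lie in the subspace attached to the side. So the coefficient $y$ of the chosen face lies there too. This says that a path of length $2k-2\ge k+1$ is defined, starting at a vector $yg_s^{-1}$. Thus $y\in U_sg_s$, a contradiction.
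\end{proof}

\begin{prop}\label{prop:convex}
Every finitely presented module $M$ has a free resolution of finite type and length at most $2$. It is presented by a convex linear graph that contains any prescribed finite set of vectors.
\end{prop}

\begin{proof}
Start from a graph that presents $M$, and adjoin edges until it contains the given vectors. Filling an open $(k+1)$-path lowers $\partial$, so finitely many fillings make the graph $(k+1)$-closed. Lemma~\ref{lem:resolution} gives the resolution. It also shows that every $(k+1)$-closed graph presenting $M$ has the same Euler characteristic, namely
\[
\chi(M):=\sum_i(-1)^i\dim\Tor^A_i(M,\F_q).
\]
Now alternate between filling one open $2$-path and making the graph $(k+1)$-closed again. Each round lowers $\Psi$, and at the end of each round $\Psi\ge5\chi(M)$. So the process stops at a convex graph.
\end{proof}

It follows that a finitely generated submodule of a finitely presented module is finitely presented, and that $\chi$ is additive on short exact sequences of such modules. A finite-dimensional module $X$ presents itself, and $\chi(X)=(2-k)\dim X$.

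\section{Integrals over the general linear group}
\label{sect:integral}

In this section we compute the mean number of embeddings of a fixed linear graph $\Gamma$ in $V_\phi$. Put $V=\F_q^n$ and $N=q^n$. We assume that $n$ is large. Constants may depend on $q$, $k$ and $\Gamma$, but not on $n$.

Fix an inclusion $W\subset V$. Let $a_1,\dots,a_k\in G$ be independent, with $a_i$ uniformly distributed among the matrices that extend the partial map on $D_{a_i}$. Thus $a_i=h_i\alpha_i$, where $\alpha_i$ is a fixed extension and $h_i$ is uniform in the pointwise stabilizer $H_i$ of $D_{a_i}$. We write $\E_\Gamma$ and $\Prob_\Gamma$ for this measure. The matrix $R=x_1\cdots x_{2k}$ lies in the pointwise stabilizer $P$ of $U_0$.

Let $\rho$ be a unitary matrix representation of $G$, and let $B_1,\dots,B_{2k}$ be fixed matrices. Consider the integral
\begin{equation}\label{eq:trace}
\E_\Gamma\tr\big(\rho(x_1)B_1\,\rho(x_2)B_2\cdots\rho(x_{2k})B_{2k}\big).
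\end{equation}
When the trace is written out, the corner $s$ carries the two indices of $B_s$, one next to each of its half-edges. So each half-edge carries two indices as well. Put $\rho'=\bar\rho$ if $S$ is orientable and $\rho'=\rho$ otherwise. The two occurrences of $a_i$ contribute $\rho(a_i)_{uy}\,\rho'(a_i)_{u'y'}$, where $u,u'$ are the indices at the half-edge $a_i$ and $y,y'$ are those at $a_i^{-1}$. Averaging over $H_i$ is the orthogonal projection on the invariants of $\rho\otimes\rho'$. Therefore
\begin{equation}\label{eq:propagator}
\E_\Gamma\big[\rho(a_i)_{uy}\,\rho'(a_i)_{u'y'}\big]=\sum_TT(u,u')\,T^\sharp(y,y'),\qquad T^\sharp={}^t\!\rho(\alpha_i)\,\bar T\,\rho'(\alpha_i),
\end{equation}
where $T$ runs over an orthonormal basis of the $H_i$-invariants. We have proved the following rule.

\begin{lem}\label{lem:link}
The integral (\ref{eq:trace}) is a sum over the choices of one basis element $T_i$ for each $i$. The summand is obtained by placing $T_i$ at the half-edge $a_i$, $T_i^\sharp$ at $a_i^{-1}$, and $B_s$ at the corner $s$, and contracting these matrices around the link.
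\end{lem}

The rule gives at once a bound that is effective for large representations.

\begin{lem}\label{lem:tail}
For every $\lam\in\hat G$, we have
\[
\dim\lam\cdot|\E_\Gamma\tr\lam(R)|\le N^{2e(\Gamma)}(\dim\lam)^{2-k}.
\]
\end{lem}

\begin{proof}
Take $\rho=\lam$ and $B_s=1$, and put $m_i=[G:H_i]\le N^{\dim D_{a_i}}$. By Frobenius reciprocity, $\rho\otimes\rho'$ has at most $m_i$ independent $H_i$-invariants, and every $H_i$-constituent of $\lam$ has dimension at least $(\dim\lam)/m_i$. The matrix $T_iT_i^*$ commutes with $H_i$ and has trace $1$. Hence $\|T_i^\sharp\|^2=\|T_i\|^2\le m_i/\dim\lam$ in operator norm. Each summand in Lemma~\ref{lem:link} is thus at most $\dim\lam\cdot\prod_i(m_i/\dim\lam)$, and there are at most $\prod_im_i$ summands.
\end{proof}

Small representations need a finer estimate, which we make on the group $P$. Let $\tau$ be an irreducible representation of $P$ that occurs in the permutation representation $\C[V^j]$ but not in $\C[V^{j-1}]$, where $j\ge1$. Note that $\dim\tau\le N^j$. We identify $V^j$ with the set of linear maps $u:E\to V$, where $E=\F_q^j$. We call these maps \emph{frames}, and write $\langle u\rangle$ for the image of $u$. Let $\rho$ be the permutation representation of $G$ on frames, and let $B_0$ be the projection on its $\tau$-isotypic component. Put
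\[
B_s=\rho(x_1\cdots x_s)^{-1}B_0\,\rho(x_1\cdots x_s).
\]
The restriction of $x_1\cdots x_s$ to $U_0$ is determined by $\Gamma$, and $B_0$ commutes with $P$. So $B_s$ is not random. It is an orthogonal projection that commutes with the pointwise stabilizer of $U_s$. Since $\rho(x_s)B_s=B_{s-1}\rho(x_s)$, the integral (\ref{eq:trace}) is a positive integer multiple of $\E_\Gamma\tr\tau(R)$.

\begin{lem}\label{lem:projection}
The kernel $B_s(u,u')$ has the following properties, in each of its two variables.
\begin{enumerate}
\item It vanishes unless $u$ and $u'$ are injective modulo $U_s$.
\item For a hyperplane $E'\subset E$, its sum over all $u'$ with a given restriction to $E'$ is zero.
\item It is $O(N^{-r})$, where $r$ is the dimension of $\langle u'\rangle$ modulo $\langle u\rangle+U_s$.
\end{enumerate}
The constant in \textup{(3)} depends only on $q$, $j$ and $f(\Gamma)$.
\end{lem}

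\begin{proof}
We may assume $s=0$. The $P$-orbit of a frame that is not injective modulo $U_0$ is isomorphic to an orbit in $V^{j-1}$. The functions that depend only on the restriction to $E'$ form a copy of $\C[V^{j-1}]$. Neither representation contains $\tau$, which proves (1) and (2).

We prove (3) by induction on $r$. The entries of a projection are at most $1$, which settles $r=0$. For $r\ge1$, take a hyperplane $E'$ that contains $u'^{-1}(\langle u\rangle+U_0)$, and a vector $z\in E\setminus E'$. The space $Z=\langle u\rangle+U_0+u'(E')$ has bounded size and does not contain $u'(z)$. Consider the frames that agree with $u'$ on $E'$. The $N-|Z|$ frames that send $z$ outside $Z$ all give the value $B_0(u,u')$, by invariance. The other $|Z|$ frames give $O(N^{1-r})$, by induction. Now apply (2).
\end{proof}

The next proposition is the main estimate.

\begin{prop}\label{prop:key}
With constants that depend also on $j$, we have
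\[
\dim\tau\cdot\E_\Gamma\tr\tau(R)=
\begin{cases}
O(N^{-1})&\text{if $\Gamma$ is convex},\\
O(1)&\text{if $\Gamma$ is $k$-closed},\\
O(N^{\partial(\Gamma)/2})&\text{in general}.
\end{cases}
\]
\end{prop}

\begin{proof}
\emph{Step 1: orbits.} In Lemma~\ref{lem:link} we use the basis $T=|O|^{-1/2}\,1_O$, where $O$ runs over the $H_i$-orbits on pairs of frames. Then $T^\sharp=|O|^{-1/2}\,1_{O\alpha_i}$. With $D=D_{a_i}$, the orbit of $(u,u')$ is determined by the relation space
\[
\Rel(u,u')=\{(z,z',d)\in E\times E\times D\mid u(z)+u'(z')=d\}.
\]
So the number of orbits is bounded, and it suffices to estimate the term of one choice $O_1,\dots,O_k$. By Lemma~\ref{lem:projection}(1), we may assume that each frame of each orbit is injective modulo the space $U_s$ of its corner.

Let $u$ be the frame at the start of the side $x_s$. Define the \emph{contact space} of the side by
\[
K_s=\big((\langle u\rangle+U_{s-1})\cap D_{x_s}\big)/U_{s-1},\qquad m_s=j-\dim K_s .
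\]
It depends only on the chosen orbits. The corresponding space at the end of the side is $K_sx_s\subset W/U_s$. The number $m_s$ is the dimension of $\langle u\rangle$ modulo $D_{x_s}$. The orbit $O_i$ has size of order $N^{\epsilon_i}$, where $\epsilon_i$ is the dimension of $\langle u\rangle+\langle u'\rangle$ modulo $D$ for $(u,u')\in O_i$. This is at least $m_s$ for each of the two sides labeled $a_i^{\pm1}$. Hence the normalizing factors contribute $O(N^{-\epsilon})$, where $\epsilon=\sum_i\epsilon_i$ is an integer and
\begin{equation}\label{eq:epsilon}
\epsilon\ge\frac12\sum_sm_s .
\end{equation}

\emph{Step 2: cancellation.} Apply M\"obius inversion in the lattice of subspaces of $E\times E\times D$. It writes $1_O$ as a bounded linear combination of the indicator functions of the conditions $\Rel(u,u')\supset\Lambda$, where $\Lambda$ contains the relation space of $O$. Suppose that $\Lambda$ does not project onto the first factor $E$. Then the indicator depends on $u$ only through its restriction to a hyperplane. By Lemma~\ref{lem:projection}(2), it is annihilated by the projection at the adjacent corner. The same holds for $u'$. In the surviving terms, therefore, $\langle u\rangle+D=\langle u'\rangle+D$, and the relations of $O$ still hold.

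We do this at all $2k$ half-edges, and then take absolute values. The term under study is at most a constant times
\begin{equation}\label{eq:framesum}
N^{-\epsilon}\sum\ \prod_sN^{-r_s}.
\end{equation}
The sum is over $4k$ frames, two at each corner. The two frames at the corner $s$ have $j$-dimensional images in $V/U_s$, and these meet in dimension $j-r_s$. The frames satisfy two further conditions.
\begin{itemize}
\item[(a)] The two frames at a half-edge have the same span modulo $W$.
\item[(b)] At the corner $s$, the image of the frame next to $x_s^{-1}$ contains $K_sx_s$, and the image of the frame next to $x_{s+1}$ contains $K_{s+1}$.
\end{itemize}

\emph{Step 3: counting.} Sort the $4k$-tuples of frames by all the linear relations among their vectors and $W$. There are boundedly many classes. A class has at most $N^h$ members, where $h$ is the dimension of the span of all the frames modulo $W$. Fix a class, and let $\nu$ be the least dimension of a single frame modulo $W$.

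Travel once around the link, starting from a half-edge where $\nu$ is attained. At the corner $s$, let $X$ and $X'$ be the images in $V/U_s$ of the frames by which we enter and leave. Let $Y$ and $Y'$ be their intersections with $W/U_s$, and put
\[
t_s=\dim(Y+Y')-\dim Y=\dim Y'-\dim(Y\cap Y')\ge0 .
\]
The subspace $(X\cap X')+Y'$ of $X'$ has dimension $j-r_s+t_s$, and it lies in $X+W/U_s$. So the corner adds at most $r_s-t_s$ to the span modulo $W$. By (a), a half-edge adds nothing. Hence $h\le\nu+\sum_s(r_s-t_s)$. After multiplication by $\dim\tau\le N^j$, the class contributes $O(N^\Xi)$ to (\ref{eq:framesum}), where
\begin{equation}\label{eq:Xi}
\Xi=j+\nu-\sum_st_s-\epsilon
\end{equation}
is an integer.

\emph{Step 4: the Gauss--Bonnet inequality.} For any $\Gamma$, we have $\nu\le j$ and $\dim K_s\le\dim D_{x_s}-f$. So $\sum_sm_s\ge2kj-\partial(\Gamma)$, and (\ref{eq:epsilon}) gives $\Xi\le(2-k)j+\partial(\Gamma)/2$. This proves the third estimate.

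Now suppose that $\Gamma$ is $L$-closed, where $2\le L\le k$. Since $\dim Y\le j-\nu$, condition (b) gives
\[
\dim(K_sx_s+K_{s+1})\le\dim(Y+Y')\le j-\nu+t_s .
\]
Therefore $K_sx_s\cap K_{s+1}$ has codimension at most $m_{s+1}-\nu+t_s$ in $K_sx_s$. Follow the space $K_{s+1}$ along $L$ consecutive sides, intersecting it at each corner with the next contact space. A nonzero vector that survives is an open $L$-path. There is none, so
\[
j-m_{s+1}-\sum_{i=1}^{L-1}(m_{s+i+1}-\nu+t_{s+i})\le0 .
\]
Summing over $s$, we find
\[
L\sum_sm_s+(L-1)\sum_st_s\ge2k\big(j+(L-1)\nu\big).
\]
Together with (\ref{eq:epsilon}) and (\ref{eq:Xi}), this yields
\[
\Xi\le j\Big(1-\frac kL\Big)+\nu\Big(1-\frac{k(L-1)}L\Big)-\Big(1-\frac{L-1}{2L}\Big)\sum_st_s\le j\Big(1-\frac kL\Big).
\]
For $L=k$ we get $\Xi\le0$. For $L=2$ we get $\Xi<0$, and hence $\Xi\le-1$.
\end{proof}

To assemble the estimates we quote two facts. The \emph{level} of $\lam\in\hat G$ is the least $j$ such that the product of $\lam$ and some linear character occurs in $\C[V^j]$. Guralnick, Larsen and Tiep \cite{GLT} proved that a representation of level $j$ has dimension at least $q^{j(n-j)}$, and dimension greater than $q^{n^2/4-2}$ if $j\ge n/2$. Also $|\hat G|\le q^n$; see \cite{FG}.

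\begin{thm}\label{thm:embeddings}
Let $\phi\in\Hom(\pi,G)$ be uniformly distributed. For every linear graph $\Gamma$,
\[
\E\,|\Emb(\Gamma,V_\phi)|=
\begin{cases}
N^{\chi(\Gamma)}\big(1+O(N^{-1})\big)&\text{if $\Gamma$ is convex},\\
O(N^{\chi(\Gamma)})&\text{if $\Gamma$ is $k$-closed},\\
O(N^{\chi(\Gamma)+\partial(\Gamma)/2})&\text{in general}.
\end{cases}
\]
\end{thm}

\begin{proof}
Let $(N)_d=\prod_{i<d}(N-q^i)$ be the number of linear injections $\F_q^d\to V$. Let $\Prob_0$ be the measure attached to the zero graph, which is the uniform measure on $G^k$. By Bayes' formula,
\begin{equation}\label{eq:bayes}
\E\,|\Emb(\Gamma,V_\phi)|=\frac{(N)_{v(\Gamma)}}{\prod_i(N)_{\dim D_{a_i}}}\cdot\frac{\Prob_\Gamma(R=1)}{\Prob_0(R=1)} .
\end{equation}
The character of the regular representation gives
\[
|G|\,\Prob_\Gamma(R=1)=\sum_{\lam\in\hat G}\dim\lam\cdot\E_\Gamma\tr\lam(R).
\]
Put $J=4e(\Gamma)+3$. A representation of level greater than $J$ has dimension at least $N^{(J+1)/2}$. By Lemma~\ref{lem:tail}, all of them together contribute at most $N^{2e+1-(J+1)/2}=N^{-1}$.

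Let $\mathcal X$ be the set of irreducible constituents of $\C[V^J]$. The remaining representations are $(\omega\circ\det)\otimes\lam$, with $\lam\in\mathcal X$ and $\omega$ a character of $\F_q^\times$. The pointwise stabilizer of a proper subspace of $V$ has surjective determinant. So for $\omega\ne1$, the character $\omega\circ\det$ does not occur in $\C[V^{2J}]$, even after restriction to $H_1$. This has two consequences. First, the representations just listed are distinct. Second, if $S$ is non-orientable and $\omega^2\ne1$, then $\E_\Gamma[\omega(\det R)\tr\lam(R)]=0$. Indeed, $\tr\lam(R)$ is a matrix coefficient of $\C[V^{2J}]$ as a function of $h_1$, and $\omega(\det R)$ is proportional to $\omega^2(\det h_1)$. In all other cases $\omega(\det R)=1$. Let $\kappa$ be the number of characters $\omega$ in these other cases. It is $q-1$ for orientable $S$ and $\gcd(2,q-1)$ otherwise.

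Restricting to $P$, we obtain
\[
|G|\,\Prob_\Gamma(R=1)=\kappa\sum_{\tau\in\hat P}c_\tau\,\E_\Gamma\tr\tau(R)+O(N^{-1}),
\qquad c_\tau=\sum_{\lam\in\mathcal X}\dim\lam\cdot\langle\lam|_P,\tau\rangle .
\]
Frobenius reciprocity gives $0\le c_\tau\le[G:P]\dim\tau$. For the trivial representation, $c_1=[G:P]=(N)_{f(\Gamma)}$, because $\C[G/P]\subset\C[V^J]$. If $c_\tau\ne0$, then $\tau$ occurs in $\C[V^J]$. The number of such $\tau$ is at most the number of $P$-orbits on $V^{2J}$, which is bounded. So Proposition~\ref{prop:key} gives
\[
|G|\,\Prob_\Gamma(R=1)=\kappa\,(N)_{f(\Gamma)}\,(1+\eta),
\]
where $\eta$ is $O(N^{-1})$, $O(1)$ or $O(N^{\partial(\Gamma)/2})$ in the three cases. The zero graph is convex. Substituting in (\ref{eq:bayes}) proves the theorem.
\end{proof}

\section{Graphical expansion of the number of module homomorphisms}
\label{sect:expansion}

We now sort the homomorphisms from a given module by linear graphs. This is the linear counterpart of the resolutions of \cite{MP}.

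\begin{prop}\label{prop:tree}
Let $M$ be finitely presented. There is a finite family $\mathcal G$ of linear graphs, each with a surjection $M\to M_\Gamma$, such that
\begin{equation}\label{eq:partition}
\Hom_A(M,V)=\bigsqcup_{\Gamma\in\mathcal G}\Emb(\Gamma,V)
\end{equation}
for every $A$-module $V$. Each $\Gamma\in\mathcal G$ either is convex with $\chi(\Gamma)\ge0$, or satisfies $\E\,|\Emb(\Gamma,V_\phi)|=O(N^{-1})$.
\end{prop}

\begin{proof}
Let $\Gamma_0$ present $M$. A homomorphism $M\to V$ maps $\Gamma_0$ onto one of finitely many quotient graphs, embedded in $V$. We enlarge this graph $\Gamma$ inside $V$ by repeatedly using the first of the following rules that applies.
\begin{enumerate}
\item If $\chi(\Gamma)+\partial(\Gamma)/2<0$, stop.
\item If there is an open $k$-path, fill it.
\item If $\chi(\Gamma)<0$, stop.
\item If there is an open $2$-path, fill it.
\item Stop.
\end{enumerate}
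The path to be filled is chosen as a function of the abstract graph alone. The result of a filling is determined by the linear relations among $W$ and the adjoined vectors. There are finitely many possible results $\Gamma'$, and restriction identifies $\bigsqcup_{\Gamma'}\Emb(\Gamma',V)$ with $\Emb(\Gamma,V)$. We obtain a finitely branching tree of graphs, which does not depend on $V$.

Suppose that the tree has an infinite branch. By Lemma~\ref{lem:potential}, $\Psi$ tends to $-\infty$ along it, and so does $\chi$. From some point on, rule (4) is never reached. Then only $k$-paths are filled, and $\partial$ does not increase. Eventually rule (1) applies, a contradiction. By K\H{o}nig's lemma the tree is finite. Let $\mathcal G$ be its set of leaves. Those that stop at (1) or (3) have mean $O(N^{-1})$, by Theorem~\ref{thm:embeddings}. Those that stop at (5) are convex with $\chi\ge0$.
\end{proof}

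\begin{thm}\label{thm:main}
For every finitely presented $A$-module $M$, the numbers $b(M)$ and $c(M)$ are finite, and
\[
\E\,|\Hom_A(M,V_\phi)|=c(M)\,N^{b(M)}\big(1+O(N^{-1})\big).
\]
Moreover $\dim\Hom_A(M,V)\ge b(M)\dim V$ for every finite-dimensional module $V$. In particular, for all $t\ge0$,
\begin{equation}\label{eq:tight}
\limsup_{n\to\infty}\Prob\big(\dim\Hom_A(M,V_\phi)\ge b(M)\,n+t\big)\le c(M)\,q^{-t}.
\end{equation}
\end{thm}

\begin{proof}
Let $\mathcal G_+$ be the set of convex $\Gamma\in\mathcal G$ with $\chi(\Gamma)\ge0$. It contains the zero graph. Let $b$ be the maximum of $\chi$ on $\mathcal G_+$, and let $c$ be the number of graphs that attain it. Theorem~\ref{thm:embeddings} and Proposition~\ref{prop:tree} give the graphical expansion
\[
\E\,|\Hom_A(M,V_\phi)|=\sum_{\Gamma\in\mathcal G_+}N^{\chi(\Gamma)}\big(1+O(N^{-1})\big)=c\,N^b\big(1+O(N^{-1})\big).
\]
We must identify $b$ and $c$. Each $\Gamma\in\mathcal G_+$ gives a quotient $M_\Gamma$ of $M$ with $\chi(M_\Gamma)=\chi(\Gamma)$. Distinct graphs give distinct quotients, because the map $M\to M_\Gamma$ lies in the part of (\ref{eq:partition}) indexed by $\Gamma$.

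Conversely, let $Q$ be a finitely presented quotient of $M$ with $\chi(Q)\ge b$. The map $M\to Q$ lies in $\Emb(\Gamma,Q)$ for some $\Gamma\in\mathcal G$. By Proposition~\ref{prop:convex}, $Q$ is presented by a convex graph $\Gamma'$ that contains the vectors of $\Gamma$. As subsets of $\Hom_A(M,V_\phi)$, we have $\Emb(\Gamma',V_\phi)\subset\Emb(\Gamma,V_\phi)$. Comparing means, we see that $\Gamma\in\mathcal G_+$ and $\chi(\Gamma)=\chi(Q)=b$.

Suppose that the surjection $M_\Gamma\to Q$ kills some $z\ne0$. Present $M_\Gamma$ by a convex graph $\Gamma''$ that contains $z$ and the vectors of $\Gamma$. Then $\Emb(\Gamma',V_\phi)$ and $\Emb(\Gamma'',V_\phi)$ are disjoint subsets of $\Emb(\Gamma,V_\phi)$, since the maps in the first kill $z$ and those in the second do not. But all three sets have mean size $(1+o(1))N^b$. This contradiction shows that $Q=M_\Gamma$. Hence $b=b(M)$ and $c=c(M)$.

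For the lower bound, take a quotient $Q$ with $\chi(Q)=b(M)$. It has no finite-dimensional submodule $X\ne0$, since $\chi(Q/X)=\chi(Q)+(k-2)\dim X$. Let $L$ be any left $A$-module. By Poincar\'e duality, $\Tor_2^A(Q,L)=H_2(\pi;Q\otimes L)$ is the space of tensors on which $\pi$ acts by the orientation character. For such a tensor $\xi$, the smallest subspace $X\subset Q$ with $\xi\in X\otimes L$ is a finite-dimensional submodule. So $\Tor_2^A(Q,L)=0$. Taking $L=V^*$ and using a free resolution of $Q$, we obtain
\[
\dim\Hom_A(M,V)\ge\dim(Q\otimes_AV^*)=\chi(Q)\dim V+\dim\Tor_1^A(Q,V^*)\ge b(M)\dim V .
\]
Finally, (\ref{eq:tight}) is Markov's inequality.
\end{proof}

The group $\pi$ is bi-orderable \cite{RW}. So $A$ embeds in a division ring $\cD$, the ring of Malcev--Neumann series \cite{Neumann}. Taking $L=\cD$ in the last step of the proof gives
\begin{equation}\label{eq:division}
b(M)\le\dim_\cD(M\otimes_A\cD).
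\end{equation}

\begin{ex}\label{ex:element}
Let $a\in A$ be nonzero and put $M=A/aA$. Then $\Hom_A(M,V_\phi)=\ker\phi(a)$. Since $A$ is a domain, $\chi(M)=0$. Since $a$ is invertible in $\cD$, (\ref{eq:division}) gives $b(M)=0$. Thus the mean size of $\ker\phi(a)$ converges to the positive integer $c(M)$.
\end{ex}

\begin{ex}
Let $M$ be the cokernel of a matrix $\mathbf a$ over $A$ with $r$ rows, so that $\Hom_A(M,V)$ consists of the solutions $y\in V^r$ of $y\mathbf a=0$. In every representation of dimension $n$, the rank of $\mathbf a$ is at most $(r-b(M))n$. By (\ref{eq:tight}), the rank in a random representation falls short of this by an amount that is bounded in probability.
\end{ex}

\section{Limit distributions for representations of surface groups}
\label{sect:limit}

It remains to compute $c(M)$ for the modules attached to curves, and to pass from moments to distributions. We use standard properties of hyperbolic surface groups. Every nontrivial element lies in a unique maximal cyclic subgroup, and that subgroup is its own normalizer. Finitely many nontrivial elements of distinct maximal cyclic subgroups have powers that freely generate a free group. We also use Scott's theorem \cite{Scott}: every finitely generated subgroup of $\pi$ is the fundamental group of a compact incompressible subsurface of a finite cover of $S$.

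\begin{lem}\label{lem:independent}
Let $Q$ be a finitely presented module with $\chi(Q)\ge0$, spanned by vectors that have nontrivial stabilizers in $\pi$. Suppose that the nonzero vectors $z_1,\dots,z_m\in Q$, $m\ge1$, are fixed by nontrivial elements $\eta_1,\dots,\eta_m$ of distinct maximal cyclic subgroups. Then $z_1+\dots+z_m\ne0$.
\end{lem}

\begin{proof}
Let $\pi$ act on $\cL=Q\otimes_{\F_q}\cD$ by $(z\otimes d)g=zg\otimes g^{-1}d$. We need two observations about an element $\eta\ne1$ of $\pi$.

First, $\xi\eta=\pm\xi$ implies $\xi=0$. Otherwise the smallest subspace $Y\subset\cD$ with $\xi\in Q\otimes Y$ is nonzero, finite-dimensional over $\F_q$, and stable under left multiplication by $\eta$. It is then annihilated by a nonzero polynomial in $\eta$, which is impossible in a division ring.

Second, if $z\eta=z$, then
\begin{equation}\label{eq:boundary}
z\otimes d=\xi\eta-\xi\qquad\text{for}\qquad\xi=z\otimes(\eta^{-1}-1)^{-1}d .
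\end{equation}

Replace the $\eta_i$ by powers, so that they freely generate a subgroup $F$. By Scott's theorem, $F=\pi_1(\Sigma)$ for an incompressible subsurface $\Sigma$ of a finite cover $S'$ of $S$. Put $\pi'=\pi_1(S')$. The groups $H_i(S';\cL)=\Tor_i^{\F_q[\pi']}(Q,\cD)$ are vector spaces over $\cD$. Restricting a finite free resolution of $Q$ to $\pi'$, we see that the alternating sum of their dimensions is $[\pi:\pi']\chi(Q)\ge0$. The first observation and Poincar\'e duality give $H_2(S';\cL)=0$. The hypothesis on stabilizers and (\ref{eq:boundary}) give $H_0(S';\cL)=0$. Hence $H_1(S';\cL)=0$.

Each component of the complement of $\Sigma$ contains a loop that is nontrivial in $\pi$. By excision, Lefschetz duality and the first observation, $H_2(S',\Sigma;\cL)=0$. So $H_1(F;\cL)=H_1(\Sigma;\cL)$ injects into $H_1(S';\cL)$, and therefore vanishes. Since $F$ is free on the $\eta_i$, this means that the map
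\[
\cL^m\longrightarrow\cL,\qquad(\xi_i)\longmapsto\sum_i(\xi_i\eta_i-\xi_i)
\]
is injective. By (\ref{eq:boundary}), it sends a nonzero element to $(z_1+\dots+z_m)\otimes1$.
\end{proof}

Let $\gamma_1,\dots,\gamma_l$ be primitive elements of $\pi$, none conjugate to another or to the inverse of another. We write $V_i$ for $\F_q^n$ regarded as an $\F_q[t^{\pm1}]$-module through $\phi(\gamma_i)$, and $\Inj$ for the set of injective module homomorphisms.

\begin{thm}\label{thm:moments}
For all finite $\F_q[t^{\pm1}]$-modules $X_1,\dots,X_l$,
\[
\E\prod_{i=1}^l|\Inj(X_i,V_i)|=1+O(q^{-n}).
\]
\end{thm}

\begin{proof}
Put $C_i=\langle\gamma_i\rangle$ and $M=\bigoplus_iX_i\otimes_{\F_q[C_i]}A$. Then
\[
|\Hom_A(M,V_\phi)|=\prod_i|\Hom(X_i,V_i)| .
\]
A finite $\F_q[t^{\pm1}]$-module has a two-term free resolution with equal ranks. So $\chi(M)=0$, and the same holds when each $X_i$ is replaced by a quotient.

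Let $Q$ be a finitely presented quotient of $M$ with $\chi(Q)\ge0$, and let $\bar X_i$ be the image of $X_i$ in $Q$. The module $Q$ is the sum of the subspaces $\bar X_ig$, for $1\le i\le l$ and $g\in C_i\backslash\pi$. Since $\bar X_i$ is finite, the subspace $\bar X_ig$ is fixed pointwise by a nontrivial element of $g^{-1}C_ig$. These maximal cyclic subgroups are distinct. By Lemma~\ref{lem:independent} the sum is direct, so $Q=\bigoplus_i\bar X_i\otimes_{\F_q[C_i]}A$.

Thus $b(M)=0$, and $c(M)$ is the number of tuples of quotients $(\bar X_1,\dots,\bar X_l)$. On the other hand, $\prod_i|\Hom(X_i,V_i)|$ is the sum of $\prod_i|\Inj(\bar X_i,V_i)|$ over the same tuples. The result follows from Theorem~\ref{thm:main} by induction on $\sum_i\dim X_i$.
\end{proof}

\begin{ex}
Take $l=1$ and $X=\F_q[t]/(t^m-1)$. Then $\Hom(X,V_1)$ is the fixed space of $\phi(\gamma_1^m)$. The quotients of $X$ correspond to the monic divisors of $t^m-1$, and we obtain (\ref{eq:introfix}). In particular a primitive curve fixes on average one nonzero vector, however often it crosses itself.
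\end{ex}

The following inversion formula is a special case of the moment method of Sawin and Wood \cite{SW}. We include the short proof.

\begin{lem}\label{lem:inversion}
Let $\mathcal O$ be a ring that has finitely many finite simple modules $Z_1,\dots,Z_r$, and finite groups $\Ext^1$ between finite modules. Let $B_n$ be random finite $\mathcal O$-modules with $\E\,|\Inj(X,B_n)|\to1$ for every finite module $X$. Define $q_i$ and $h_i$ by
\[
q_i=|\End Z_i|,\qquad q_i^{h_i}=|\Ext^1(Z_i,X)|\big/|\Hom(Z_i,X)|.
\]
Then
\[
\lim_{n\to\infty}\Prob(B_n\cong X)=\frac1{|\Aut X|}\prod_{i=1}^r\prod_{d\ge1}\big(1-q_i^{\,h_i-d}\big).
\]
\end{lem}

\begin{proof}
For $\mathbf d=(d_1,\dots,d_r)$, put $Z^{\mathbf d}=\bigoplus_iZ_i^{d_i}$. Let $n_{\mathbf d}$ count the pairs that consist of an injection $X\to B_n$ and a submodule of its cokernel isomorphic to $Z^{\mathbf d}$. Sorting the pairs by the resulting extension $Y$ of $Z^{\mathbf d}$ by $X$, we get
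\[
n_{\mathbf d}=\sum_{Y\in\Ext^1(Z^{\mathbf d},X)}\frac{|\Inj(Y,B_n)|}{|\Hom(Z^{\mathbf d},X)|\,|\Aut Z^{\mathbf d}|},
\qquad
\E\,n_{\mathbf d}\longrightarrow\prod_i\frac{q_i^{h_id_i}}{|GL_{d_i}(\F_{q_i})|}.
\]
A finite module is zero exactly when its socle is zero. The Gaussian binomial coefficients satisfy
\[
\sum_d(-1)^dq_i^{\binom d2}\binom md_{q_i}=\delta_{m,0},
\]
and the error of the partial sum over $d<D$ is at most the absolute value of the term $d=D$. Apply this to the multiplicities $m$ in the socle of each cokernel. It gives
\[
|\Aut X|\cdot1_{B_n\cong X}=\sum_{\mathbf d}n_{\mathbf d}\prod_i(-1)^{d_i}q_i^{\binom{d_i}2}.
\]
If the sum is cut off at $\max d_i<D$, the error is at most the sum of the absolute values of the terms with $\max d_i=D$. Take expectations, let $n\to\infty$, and then let $D\to\infty$. This is justified because the limiting series converges absolutely. Its $i$-th factor is, by Euler's identity,
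\[
\sum_{d\ge0}\frac{(-1)^dq_i^{h_id}}{(q_i-1)(q_i^2-1)\cdots(q_i^d-1)}=\prod_{d\ge1}\big(1-q_i^{\,h_i-d}\big).\qedhere
\]
\end{proof}

\begin{thm}\label{thm:CL}
The primary components $V_{i,p}$ converge jointly in distribution to independent Cohen--Lenstra modules. That is, (\ref{eq:introCL}) holds.
\end{thm}

\begin{proof}
Let $\mathcal O$ be the product, over $(i,p)\in I$, of the completions of $\F_q[t]$ at $p$. Put $B_n=\bigoplus_{(i,p)\in I}V_{i,p}$. The hypothesis of Lemma~\ref{lem:inversion} holds by Theorem~\ref{thm:moments}. Over a discrete valuation ring, $\Hom$ and $\Ext^1$ between finite modules have the same size, so every $h_i$ is zero.
\end{proof}

Our last result concerns arbitrary elements of the group algebra. Following the terminology of Cohn \cite{Cohn} for free ideal rings, we call a finitely presented module $M$ a \emph{torsion module} if $b(M)=\chi(M)=0$.

\begin{thm}\label{thm:corank}
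For every torsion module $M$, the random variable $\dim\Hom_A(M,V_\phi)$ converges in distribution. In particular, $\dim\ker\phi(a)$ converges in distribution for every nonzero $a\in\F_q[\pi]$.
\end{thm}

\begin{proof}
We first show that torsion modules form an abelian subcategory. A finitely presented quotient of $Q\oplus Q'$ is an extension of a quotient of $Q'$ by a quotient of $Q$. So direct sums of torsion modules are torsion. Now let $Q\to Q'$ be a map of torsion modules. Its image and cokernel both have $\chi\le0$, and these two numbers add up to $0$. So both modules are torsion. The kernel $K$ then has $\chi(K)=0$. For a finitely generated $K'\subset K$, we have $\chi(K/K')=\chi(Q/K')\le0$, so $K$ is torsion as well.

In this category an object $Q$ has exactly $c(Q)$ quotient objects, a finite number. Hence objects have finite length. The sets of morphisms are finite too, since the graph of a morphism is a subobject of a direct sum.

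Let $\mathcal C$ be the full subcategory of subquotient objects of the powers of $M$. In an abelian category over a field, with objects of finite length and finite-dimensional morphism spaces, such a subcategory has a projective generator \cite[2.14]{Deligne}. So $\mathcal C$ is equivalent to the category of finite modules over a finite algebra $\mathcal O$. The left exact functor $\Hom_A(-,V_\phi)$ on $\mathcal C$ is represented by a finite $\mathcal O$-module $B_n$, its value on $\mathcal O$.

By Theorem~\ref{thm:main}, $\E\,|\Hom_{\mathcal O}(X,B_n)|$ converges to the number of quotients of $X$. By induction on $X$, it follows that $\E\,|\Inj(X,B_n)|\to1$. So Lemma~\ref{lem:inversion} gives the limit of $\Prob(B_n\cong X)$ for each $X$. These limits add up to $1$, because $\E\,|B_n|=\E\,|\Hom_{\mathcal O}(\mathcal O,B_n)|$ is bounded. Thus $B_n$ converges in distribution, and so does $\dim\Hom_A(M,V_\phi)=\dim\Hom_{\mathcal O}(M,B_n)$. The last assertion follows from Example~\ref{ex:element}.
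\end{proof}

\begin{rem}
The orientability of $S$ affects the count (\ref{eq:classical}) through the factor $\kappa$ in the proof of Theorem~\ref{thm:embeddings}. That factor cancels in (\ref{eq:bayes}). This is why orientable and non-orientable surfaces obey the same formulas (\ref{eq:intromain})--(\ref{eq:introCL}).
\end{rem}

\begin{thebibliography}{99}

\bibitem{AD}
Grigori Avramidi and Thomas Delzant,
\emph{Group rings and hyperbolic geometry},
arXiv:2309.16791 (2023).

\bibitem{Cassidy}
Ewan Cassidy,
\emph{Word maps and surface relations in symmetric groups},
arXiv:2608.02210 (2026).

\bibitem{CL}
Henri Cohen and Hendrik W.~Lenstra, Jr.,
\emph{Heuristics on class groups of number fields},
Lecture Notes in Mathematics \textbf{1068} (1984), 33--62.

\bibitem{Cohn}
Paul M.~Cohn,
\emph{Free ideal rings and localization in general rings},
Cambridge University Press, 2006.

\bibitem{Dahlqvist}
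Antoine Dahlqvist,
\emph{Large $N$ limit of Wilson loops on orientable closed surfaces in the light of Koike--Schur--Weyl duality and spin networks},
arXiv:2603.11374 (2026).

\bibitem{Davis}
Michael W.~Davis,
\emph{The geometry and topology of Coxeter groups},
Princeton University Press, 2008.

\bibitem{Deligne}
Pierre Deligne,
\emph{Cat\'egories tannakiennes},
in The Grothendieck Festschrift, Volume II, Birkh\"auser (1990), 111--195.

\bibitem{EJ}
Sean Eberhard and Urban Jezernik,
\emph{Babai's conjecture for high-rank classical groups with random generators},
Inventiones Mathematicae \textbf{227} (2022), 149--210.

\bibitem{EPS}
Danielle Ernst-West, Doron Puder and Matan Seidel,
\emph{Word measures on $GL_N(q)$ and free group algebras},
Algebra and Number Theory \textbf{18} (2024), 2047--2090.

\bibitem{FS}
Georg Frobenius and Issai Schur,
\emph{\"Uber die reellen Darstellungen der endlichen Gruppen},
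Sitzungsberichte der k\"oniglich preussischen Akademie der Wissenschaften (1906), 186--208.

\bibitem{Fulman}
Jason Fulman,
\emph{Random matrix theory over finite fields},
Bulletin of the American Mathematical Society \textbf{39} (2002), 51--85.

\bibitem{FG}
Jason Fulman and Robert Guralnick,
\emph{Bounds on the number and sizes of conjugacy classes in finite Chevalley groups with applications to derangements},
Transactions of the American Mathematical Society \textbf{364} (2012), 3023--3070.

\bibitem{GLT}
Robert Guralnick, Michael Larsen and Pham Huu Tiep,
\emph{Character levels and character bounds},
Forum of Mathematics, Pi \textbf{8} (2020), e2.

\bibitem{LS}
Martin W.~Liebeck and Aner Shalev,
\emph{Fuchsian groups, finite simple groups and representation varieties},
Inventiones Mathematicae \textbf{159} (2005), 317--367.

\bibitem{Magee}
Michael Magee,
\emph{Random unitary representations of surface groups I, II},
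Communications in Mathematical Physics \textbf{391} (2022), 119--171, and arXiv:2101.03224.

\bibitem{MP}
Michael Magee and Doron Puder,
\emph{The asymptotic statistics of random covering surfaces},
Forum of Mathematics, Pi \textbf{11} (2023), e15.

\bibitem{MPvH}
Michael Magee, Doron Puder and Ramon van Handel,
\emph{Strong convergence of uniformly random permutation representations of surface groups},
arXiv:2504.08988 (2025).

\bibitem{Med}
A.~D.~Mednykh,
\emph{Determination of the number of nonequivalent coverings over a compact Riemann surface},
Soviet Mathematics Doklady \textbf{19} (1978), 318--320.

\bibitem{MY}
Motohico Mulase and Josephine T.~Yu,
\emph{Non-commutative matrix integrals and representation varieties of surface groups in a finite group},
Annales de l'Institut Fourier \textbf{55} (2005), 2161--2196.

\bibitem{Neumann}
Bernhard H.~Neumann,
\emph{On ordered division rings},
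Transactions of the American Mathematical Society \textbf{66} (1949), 202--252.

\bibitem{RW}
Dale Rolfsen and Bert Wiest,
\emph{Free group automorphisms, invariant orderings and topological applications},
Algebraic and Geometric Topology \textbf{1} (2001), 311--320.

\bibitem{SW}
Will Sawin and Melanie Matchett Wood,
\emph{The moment problem for random objects in a category},
arXiv:2210.06279 (2022).

\bibitem{Scott}
Peter Scott,
\emph{Subgroups of surface groups are almost geometric},
Journal of the London Mathematical Society (2) \textbf{17} (1978), 555--565; correction, \textbf{32} (1985), 217--220.

\end{thebibliography}

\end{document}
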